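\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Cl}{\mathcal{C}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\conngon}{conn.gon}
\DeclareMathOperator{\corrdeg}{corr.deg}

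\title{Measures of association for products of many varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the degree of irrationality of the $n$-th power of any variety of general type is at least $\exp(cn/\log^4 n)$. This matches the obvious exponential upper bound up to a logarithmic factor in the exponent. The same bound holds for the gonality of any curve dominating $n$ very general curves of fixed genus $\ge 2$. We also show that a correspondence of small degree between products of curves of genus $\ge 2$ is an isomorphism on almost all of the factors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lazarsfeld and Martin \cite{MOA,MOA2} have proposed to compare algebraic varieties through the simplest correspondences that link them. Here, as with the older measures of irrationality, one expects the contributions of independent varieties to multiply. The standard tool, the Cayley--Bacharach property coming from traces of holomorphic forms, tends instead to give bounds in which they add. We show that as the number of varieties grows, the multiplicative expectation is correct up to a logarithmic factor in the exponent.

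Let $X$ be a smooth projective variety. Its \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow \PP^{\dim X}$. Its \emph{connecting gonality} $\conngon(X)$ is the least gonality of an irreducible curve through two general points of $X$ (see \cite{BDELU}). Pulling back lines gives $\conngon\le\irr$, so that
\[
\conngon(X_1\times\dots\times X_n)\ \le\ \irr(X_1\times\dots\times X_n)\ \le\ \irr(X_1)\cdots\irr(X_n).
\]
The second inequality is strict for two elliptic curves \cite{Lee}, and it is an equality for two hyperelliptic curves of genus $\ge2$ \cite{CM}. Chen and Martin \cite{Primer} ask what happens for products of many curves. The lower bounds known to us in that setting are linear in $n$, like the bound $n+1$ of Alzati and Pirola \cite{AP}.

Our first result shows that the growth is nearly exponential. It requires no genericity hypothesis.

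\begin{theoremalpha}\label{ThmA}
\leavevmode
\begin{enumerate}
\item For every variety $X$ of general type and positive dimension there is a constant $c(X)>0$ such that, for all $n\ge2$,
\[
\irr(X^n)\ \ge\ \conngon(X^n)\ \ge\ \exp\left(\frac{c(X)\,n}{\log^4 n}\right).
\]
\item There is an absolute constant $c>0$ such that, for arbitrary curves $X_1,\dots,X_n$ with genera between $2$ and $g$,
\[
\irr(X_1\times\dots\times X_n)\ \ge\ \conngon(X_1\times\dots\times X_n)\ \ge\ \exp\left(\frac{c\,n}{\log^4(ng)}\right).
\]
\end{enumerate}
\end{theoremalpha}

The \emph{joint covering gonality} of a collection of curves is the least gonality of a curve dominating all of them. It is at most the product of their gonalities, and Lazarsfeld and Martin \cite{MOA} conjecture that for two very general curves this is the right order of magnitude. In \cite[Theorem~C]{MOA2} they study the parallel question for two maps to one curve, and determine the hyperelliptic curves on the square of a very general hyperelliptic curve. Our second result treats both problems for a large number of maps.

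\begin{theoremalpha}\label{ThmB}
There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}
\item If $X_1,\dots,X_n$ are very general curves with genera between $2$ and $g$, then every curve $Z$ dominating all of them satisfies
\[
\gon(Z)\ \ge\ \exp\left(\frac{c\,n}{\log^4(ng)}\right).
\]
\item If a curve $Z$ has $n\le g-1$ distinct non-constant maps to a very general curve of genus $g$, then $\gon(Z)\ge \exp(c\,n/\log^4 g)$.
\end{enumerate}
\end{theoremalpha}

In (i), the tuple $(X_1,\dots,X_n)$ is a very general point of the product of the moduli spaces. The theorem concerns growth in $n$, and it does not address the conjecture for two curves.

Finally, the \emph{correspondence degree} $\corrdeg(X,X')$ of two varieties of the same dimension is the minimum of $\deg(T/X)\cdot\deg(T/X')$ over irreducible $T\subseteq X\times X'$ that are dominant and generically finite over both factors. Its logarithm is a metric on birational classes \cite{MOA}; see \cite{IMZ} for recent computations on surfaces. For products of curves we obtain a structure theorem, which applies in particular to self-correspondences.

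\begin{theoremalpha}\label{ThmC}
Let $X_1,\dots,X_n$ and $X_1',\dots,X_n'$ be arbitrary curves with genera between $2$ and $g$. Let $T$ be a correspondence between $\prod X_i$ and $\prod X_i'$ whose two degrees have product $k$. Then there is an integer
\[
m\ \le\ C\,\log^4(ng)\cdot\log g\cdot\log k,
\]
with $C$ an absolute constant, such that after reordering the factors one has $x_i'=f_i(x_i)$ on $T$ for all $i>m$, where the $f_i\colon X_i\to X_i'$ are isomorphisms.
\end{theoremalpha}

Thus, up to logarithmic factors, the distance between two products of curves is the number of factors in which they differ. For instance, if $X$ and $X'$ are any two non-isomorphic curves of genus $\ge2$, then $\log\corrdeg(X^n,X'^n)=n^{1-o(1)}$.

All three results come from one estimate, Theorem~\ref{Main} below. The idea is as follows. Suppose that a $k$-gonal curve $Z$ maps to all the factors, with $k$ subexponential. Then the coordinates of $Z$ satisfy many equations vanishing to high order. In the product of any $s\approx\log k\cdot\log n$ factors, these equations cut out a log canonical center $W\supseteq Z$ of small canonical degree. Each further factor to which $W$ maps, compatibly with $Z$, contributes to the canonical class of $W$, so there are few such factors. On the other hand, most of the $s$ coordinates on $W$ are rational functions of only $O(\log k)$ of them, given by formulas from a list much shorter than the list of $s$-element sets. A count then forces some $W$ to map to a positive proportion of all the factors.

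The positivity of subvarieties in general position comes from the variational method of Ein \cite{Ein} and Voisin \cite{Voisin}, which is also used in \cite{MOA}. Multiplicative bounds for complete intersections were obtained in \cite{Chen,CCZ}. Our count adapts the bound for zero patterns of R\'onyai, Babai and Ganapathy \cite{RBG}, and it borrows ideas from the container method \cite{KW} and from leave-one-out prediction \cite{HLW}.

All varieties are complex and irreducible.

\section{Preliminaries and proof of Theorems~\ref{ThmA} and~\ref{ThmB}}\label{sec2}

Let $X_1,\dots,X_n$ be smooth projective varieties with very ample divisors $L_i$, and let $Z$ be a smooth projective curve with non-constant maps $a_i\colon Z\to X_i$. We omit pullbacks of divisors from the notation. Put $d_i=L_i\cdot Z>0$, and for $I\subseteq\{1,\dots,n\}$ write
\[
X_I=\prod_{i\in I}X_i,\qquad Y_I=\PP^1\times X_I,\qquad a_I=(a_i)_{i\in I}\colon Z\to X_I .
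\]
Given positive integers $\beta$ and $\delta$, we say that $Z$ is \emph{$(\beta,\delta)$-admissible} if the following hold.
\begin{enumerate}[label={\rm(A\arabic*)}]
\item For every $i$, one has $\dim X_i\le\beta$, $\deg_{L_i}X_i\le\delta$ and $K_{X_i}\cdot Z\le\beta d_i$.
\item For every $i$, a very general point of $a_i(Z)$ lies on no rational curve in $X_i$.
\item If $W\subseteq Y_I$ is a subvariety whose projection to $X_I$ contains $a_I(Z)$, and $\widetilde W$ is a resolution of $W$, then
\[
K_{\widetilde W}-K_{\PP^1}-\frac1\beta\sum_{i\in I}L_i
\]
is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.
\end{enumerate}

Here is the main estimate. It is proved in Section~\ref{sec4}.

\begin{theorem}\label{Main}
If $Z$ is $(\beta,\delta)$-admissible, then
\[
n\ \le\ C\cdot\log^4(2n\delta)\cdot\log\gon(Z),
\]
where $C$ depends only on $\beta$.
\end{theorem}

To deduce Theorems~\ref{ThmA} and~\ref{ThmB}, we only have to verify admissibility.

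\begin{lemma}\label{VeryGeneralPoint}
Assume that $\dim X_i\le\beta$ and $\deg_{L_i}X_i\le\delta$, that $\beta L_i-K_{X_i}$ is nef, and that $K_{X_i}-\frac1\beta L_i\sim_\QQ E_i\ge0$. If $Z$ passes through a very general point of $X_1\times\dots\times X_n$, then $Z$ is $(\beta,\delta)$-admissible.
\end{lemma}

\begin{proof}
Condition (A1) is clear, and (A2) holds because $X_i$ is not uniruled.

The subvarieties of $Y_I$, suitably resolved, are the members of countably many smooth families over smooth bases. A very general point of $Y_I$ is a regular value of the maps from the total spaces of all these families to $Y_I$. If $W$ contains such a point, then the normal sheaf of $\widetilde W\to Y_I$ is generically generated by global sections, and so $K_{\widetilde W}-K_{Y_I}$ is effective. Any $W$ as in (A3) contains such a point after we apply an automorphism of $\PP^1$. Moreover its projection to $X_i$ is not contained in the support of $E_i$. This gives (A3).
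\end{proof}

When the $X_i$ are curves with genera between $2$ and $g$, we always take
\begin{equation}\label{CurveData}
L_i=3K_{X_i},\qquad \beta=9,\qquad \delta=6g.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
A curve through two very general points of the product is non-constant on every factor, so Lemma~\ref{VeryGeneralPoint} and Theorem~\ref{Main} apply to its normalization. In (i), fix a smooth model of $X$ and a very ample divisor $L$ on it. Since $K_X$ is big, the hypotheses of the lemma hold for some $\beta,\delta$ depending only on $(X,L)$. In (ii), use \eqref{CurveData}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
With the choices \eqref{CurveData}, only (A3) requires proof. Let $X$ be a curve of genus $\ge2$, let $\mathcal X$ be the total space of its Kuranishi family, and put $\mathcal E=T_{\mathcal X}|_X$. The fiber of $\mathcal E$ at $x$ is $H^0(2K_X+x)^*$. Evaluation of quadratic differentials at a point $p\in X$ gives a section
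\[
\nu_p\in H^0(X,\mathcal E(p)),
\]
the Schiffer variation at $p$. The vectors $\nu_p(x)$ with $p\ne x$ span $\mathcal E_x$.

Now take $W\subseteq Y_I$ as in (A3), of codimension $e\le|I|$, and let $\mathcal N$ be the normal sheaf of $\widetilde W\to Y_I$. Let $\mathcal Y$ be the total space of the deformation of $Y_I$ obtained by deforming the factors independently in case (i), and simultaneously in case (ii). Since the curves are very general, $\widetilde W\to Y_I$ deforms along with them. Hence the map $T_{Y_I}|_{\widetilde W}\to\mathcal N$ extends to $T_{\mathcal Y}|_{\widetilde W}$. If sections of $T_{\mathcal Y}|_{Y_I}(D_1),\dots,T_{\mathcal Y}|_{Y_I}(D_e)$ span $\mathcal N$ at a general point, their determinant shows that
\[
K_{\widetilde W}-K_{Y_I}+D_1+\dots+D_e
\]
is effective.

(i) At a general point, $\mathcal N$ is spanned by the directions of $e$ factors of $Y_I$. The direction of $\PP^1$ is given by a global vector field. The direction of $X_i$ is a linear combination of Schiffer variations of $X_i$. By multilinearity, one Schiffer variation for each of the chosen $X_i$ suffices. So
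\[
K_{\widetilde W}-K_{\PP^1}-\sum_{i\in I}(K_{X_i}-p_i)
\]
is effective for suitable $p_i\in X_i$. As $\frac23K_{X_i}-p_i$ is ample, (A3) follows.

(ii) The sections $\nu_p$ on the various factors have the same image in $H^1(X,T_X)$. Together they give a section of $T_{\mathcal Y}|_{Y_I}(\sum_{i}\mathrm{pr}_i^*p)$. Since the $a_i$ are distinct, a general point of $W$ has distinct coordinates $x_i$. At such a point the fiber of $T_{\mathcal Y}$ is $T_{\PP^1}\oplus H^0(2K_X+\sum x_i)^*$, and our section is evaluation at $p$. These evaluations span the second summand. Therefore
\[
K_{\widetilde W}-K_{\PP^1}-\sum_{i\in I}\mathrm{pr}_i^*(K_X-p_1-\dots-p_n)
\]
is effective for suitable $p_j\in X$. Since $n\le g-1<\frac23(2g-2)$, we again get (A3).
\end{proof}

\begin{remark}
The small diagonal of $X^n$ shows that a hypothesis of general position, such as (A3), is needed in Theorem~\ref{Main}.
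\end{remark}

\section{Log canonical centers through a curve}\label{sec3}

The goal of this section is Proposition~\ref{FewMaps}, which says that a log canonical center of small degree containing $Z$ maps to few of the $X_i$.

A \emph{pair} $(V,\Gamma)$ consists of a normal projective variety and an effective $\QQ$-divisor such that $K_V+\Gamma$ is $\QQ$-Cartier. Let $\eta$ be a point of the scheme $V$ at which some pair $(V,\Gamma_0)$ is klt, and suppose that $(V,\Gamma)$ is log canonical (lc) at $\eta$. Near $\eta$, every component of an intersection of lc centers is an lc center \cite[Proposition~1.5]{Kaw97}. So there is a smallest lc center containing $\eta$. We call it \emph{the center of $\Gamma$ at $\eta$}, with the convention that it is $V$ when the pair is klt at $\eta$. Nothing is assumed about the singularities away from $\eta$.

\begin{lemma}\label{Threshold}
Let $Y$ be smooth, and let $(Y,\Delta_0)$ be lc at $\eta$ with center $W_0$. Write $m$ for the codimension of $\eta$ in $W_0$. Let $\mathfrak b$ be a space of sections of a line bundle $\mathcal L$, all vanishing to order $\ge\mu\ge1$ at $\eta$. Then there is an effective divisor
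\[
\Delta\sim_\QQ\Delta_0+c\,\mathcal L,\qquad 0\le c\le m/\mu,
\]
which is lc at $\eta$ and whose center lies both in $W_0$ and in the zero locus of $\mathfrak b$.
\end{lemma}

\begin{proof}
If $\mathfrak b$ vanishes on $W_0$, take $\Delta=\Delta_0$. Otherwise let $c$ be the lc threshold at $\eta$ of the base ideal of $\mathfrak b$ with respect to $(Y,\Delta_0)$. Add to $\Delta_0$ the average of many general members of $\mathfrak b$, multiplied by $c$. The resulting pair is lc at $\eta$. Its center lies in $W_0$, and it has an lc center through $\eta$ on which $\mathfrak b$ vanishes.

To bound $c$, it suffices to show that $(Y,\Delta_0,\mathfrak m_\eta^{c'})$ is not lc at $\eta$ when $c'>m$. Suppose that it is, and let $H_1,\dots,H_m$ be general local hypersurfaces through $\eta$. Then $(Y,\Delta_0+\sum H_j,\mathfrak m_\eta^{c'-m})$ is lc at $\eta$. But the closure of $\eta$ is a component of $W_0\cap H_1\cap\dots\cap H_m$, so it is already an lc center of $(Y,\Delta_0+\sum H_j)$. This is a contradiction.
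\end{proof}

Next we need Kawamata's subadjunction theorem (\cite{Kaw98}; see also \cite[\S8.6]{Kollar}). We review its proof in order to justify the last assertion.

\begin{lemma}\label{Subadjunction}
Let $(V,\Gamma)$ and $\eta$ be as above, with center $W$. Fix an ample divisor $H$ on $V$ and a rational number $0<\epsilon<1$. Then $W$ is normal at $\eta$, and its normalization carries a pair $(W^\nu,\Gamma_W)$, klt at $\eta$, with
\[
K_{W^\nu}+\Gamma_W\ \sim_\QQ\ (K_V+\Gamma+\epsilon H)|_{W^\nu}.
\]
Suppose moreover that on an open neighborhood $V^\circ$ of $\eta$ one has $\Gamma\ge G$, where $G$ is effective, $\QQ$-Cartier, and does not contain $\eta$. Then one can arrange that $\Gamma_W\ge(1-\epsilon)G|_{W^\nu}$ over $V^\circ$.
\end{lemma}

\begin{proof}
We may assume that $W\neq V$. The usual tie-breaking \cite[\S8.7]{Kollar} replaces $\Gamma$ by $(1-\theta)\Gamma+\theta\Gamma_0$ plus effective divisors, for a small $\theta>0$. It produces a pair $(V,\Gamma_1)$, lc at $\eta$, with
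\[
\Gamma_1\ge(1-\epsilon)\Gamma,\qquad K_V+\Gamma_1\sim_\QQ K_V+\Gamma+\tfrac\epsilon2H,
\]
which has exactly one lc place $E$ whose center contains $\eta$. This center is $W$.

On a log resolution $\pi\colon V'\to V$, write $K_{V'}+E+\Gamma'=\pi^*(K_V+\Gamma_1)$, and put $\Gamma_E=\Gamma'|_E$. By relative Kawamata--Viehweg vanishing, $\pi_*\OO_{V'}(\lceil-\Gamma'\rceil)$ surjects onto $\pi_*\OO_E(\lceil-\Gamma_E\rceil)$. Since $\Gamma_1$ is effective, the first sheaf is an ideal of $\OO_V$, and it is trivial at $\eta$. Hence
\begin{equation}\label{Inclusion}
\pi_*\OO_E(\lceil-\Gamma_E\rceil)\ \subseteq\ \OO_W,
\end{equation}
with equality at $\eta$. In particular $W$ is normal at $\eta$, and $E\to W^\nu$ has connected fibers.

Choose the models so that $E\to W^\nu$ factors as $E\xrightarrow{f}W'\xrightarrow{\sigma}W^\nu$, where $\sigma$ is a resolution and $(f,\Gamma_E)$ satisfies the normal crossing conditions of \cite[Theorem~2]{Kaw98}. For a prime divisor $P\subset W'$, let $\tau_P$ be the lc threshold of $f^*P$ for $(E,\Gamma_E)$ over the generic point of $P$. Put $\mathbf D=\sum(1-\tau_P)P$. The horizontal coefficients of $\Gamma_E$ are $<1$, and the sheaf in \eqref{Inclusion} has rank one. The theorem just cited then asserts that
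\[
(K_V+\Gamma_1)|_{W'}\ \sim_\QQ\ K_{W'}+\mathbf D+\mathbf M\qquad\text{with $\mathbf M$ nef}.
\]
The coefficients of $\mathbf D$ are $<1$ over $\eta$. Since $\mathbf M+\frac\epsilon2H$ is nef and big, it is equivalent to an effective $\mathbf M'$ such that $(W',\mathbf D+\mathbf M')$ is sub-klt over $\eta$. Set $\Gamma_W=\sigma_*(\mathbf D+\mathbf M')$.

If a prime divisor $P$ of $W^\nu$ had $\tau_P>1$, then $\lceil-\Gamma_E\rceil\ge f^*P$ over the generic point of $P$, contradicting \eqref{Inclusion}. So $\sigma_*\mathbf D\ge0$. This argument is local on $V$, so over $V^\circ$ it also applies to the effective divisor $\Gamma_1-(1-\epsilon)G$. That replacement lowers $\mathbf D$ by exactly the pullback of $(1-\epsilon)G$, which proves the last assertion.
\end{proof}

Now let $Z$ be $(\beta,\delta)$-admissible, and fix a non-constant map $t\colon Z\to\PP^1$. Then $Z$ maps to each $Y_I$ by $(t,a_I)$. We write $\eta$ for the generic point of its image.

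\begin{proposition}\label{FewMaps}
Let $I$ and $S$ be disjoint sets of indices, and let $(Y_I,\Delta)$ be lc at $\eta$ with center $W$. Suppose that some subvariety $W'\subseteq Y_{I\cup S}$ contains the image of $Z$ and projects birationally onto $W$. Then
\[
\sum_{i\in S}d_i\ \le\ \beta\,(K_{X_I}+\Delta)\cdot Z.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{Subadjunction}, $W$ underlies a klt pair near $\eta$. The fibers of a projective birational morphism to a klt pair are rationally chain connected \cite{HM}. For very general $z\in Z$, the fiber of $W'\to W$ over the image of $z$ contains $a_S(z)$, so by (A2) it is a single point. By Zariski's main theorem, $W'$ is therefore the graph of a morphism $\psi\colon W^\circ\to X_S$ over a neighborhood $W^\circ$ of $\eta$ in $W$, and $\psi$ restricts to $a_S$ on $Z$.

Choose a general effective $G\sim_\QQ\frac1\beta\sum_{i\in S}L_i$ on $X_S$, so that $a_S^{-1}(G)$ is finite and maps into $W^\circ$. For a subvariety $V\subseteq W$ containing $\eta$, let $G_V$ be the divisor on $V^\nu$ obtained by pulling back $G$ over $W^\circ$ and taking the closure.

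Assume that the proposition fails, that is, $(K_{X_I}+\Delta)\cdot Z<G\cdot Z$. Consider subvarieties $V\subseteq W$, containing $\eta$ and normal there, with the following property. There are a pair $(V^\nu,\Gamma)$ which is klt at $\eta$, a rational number $b\ge0$, and a $\QQ$-divisor $\Lambda$ on $Y_I$, such that
\begin{equation}\label{Stage}
K_{V^\nu}+\Gamma\sim_\QQ K_{\PP^1}+\Lambda,\qquad \Gamma\ge b\,G_V,\qquad \Lambda\cdot Z<(1+b)\,G\cdot Z.
\end{equation}
By Lemma~\ref{Subadjunction}, $W$ itself is an example, with $b=0$ and $\Lambda=K_{X_I}+\Delta+\epsilon H$ for $H$ ample on $Y_I$ and $\epsilon$ small. Take an example $V$ of minimal dimension.

Apply (A3) to the closure of the graph of $\psi|_V$, and push forward to $V^\nu$. This gives $K_{V^\nu}\sim_\QQ K_{\PP^1}+G_V+\Theta_0$ with $\Theta_0\ge0$. The divisor
\[
\Theta\ =\ G_V+\Theta_0+\Gamma\ \sim_\QQ\ \Lambda
\]
is $\QQ$-Cartier and satisfies $\Theta\ge(1+b)G_V$. If its support did not contain $\eta$, we could pull it back to $Z$ and find $\Lambda\cdot Z\ge(1+b)\,G\cdot Z$. So its support contains $\eta$.

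Let $a>0$ be the lc threshold of $\Theta$ for $(V^\nu,\Gamma)$ at $\eta$. The center of $\Gamma+a\Theta$ at $\eta$ maps birationally onto a proper subvariety $V_1\subset V$, and
\[
K_{V^\nu}+\Gamma+a\Theta\sim_\QQ K_{\PP^1}+(1+a)\Lambda,\qquad \Gamma+a\Theta\ge\bigl(b+a(1+b)\bigr)G_V.
\]
Lemma~\ref{Subadjunction} provides a pair on $V_1^\nu$, klt at $\eta$, satisfying the first two conditions of \eqref{Stage} with
\[
\Lambda_1=(1+a)\Lambda+\epsilon H,\qquad b_1=(1-\epsilon)\bigl(b+a(1+b)\bigr).
\]
As $\epsilon\to0$ we have $1+b_1\to(1+a)(1+b)$, so the third condition also holds for small $\epsilon$. This contradicts the minimality of $V$.
\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{sec4}

Let $Z$ be $(\beta,\delta)$-admissible, and let $t\colon Z\to\PP^1$ have degree $k=\gon(Z)$. By (A2) we have $k\ge2$, so we may assume that $n$ is large in terms of $\beta$. In this section logarithms are to base $2$, and $C$ denotes various constants depending only on $\beta$. Put
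\[
r=\beta+1,\qquad\lambda=\log(2n\delta),\qquad \KK=\CC(t)\ \subseteq\ F=\CC(Z).
\]

A general linear projection of $(X_i,L_i)$ identifies a neighborhood of the generic point of $a_i(Z)$ with an open subset of an affine hypersurface $\{P_i=0\}$ of degree $\le\delta$. Denote the affine coordinates by $x_u$, $u\in\UU_i$, where $|\UU_i|\le r$ and the sets $\UU_i$ are disjoint. Write $\UU_I=\bigcup_{i\in I}\UU_i$. The restrictions of the coordinates to $Z$ form a tuple $\xi=(\xi_u)$ of elements of $F$. We also regard the $x_u$ as indeterminates. A polynomial of degree $\le e_0$ in $t$, and of degree $\le e_i$ in the variables of $\UU_i$ for each $i$, defines a section of a line bundle whose degree on $Z$ is $e_0k+\sum e_id_i$.

For $D>0$, let $V(D)\subseteq\CC[x]$ be the space of polynomials having degree $\le D/d_i$ in the variables of $\UU_i$, for every $i$. Define
\[
h(D)=\dim_\KK\ \mathrm{Im}\bigl(\KK\otimes V(D)\longrightarrow F\bigr),
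\]
the map being evaluation at $\xi$. The function $h$ is non-decreasing, and $1\le h\le k$.

The degrees $d_i$ may be of very different sizes, so we treat one scale at a time.

\begin{proposition}\label{OneScale}
Fix $D>0$, and put
\[
\Cl=\{i\mid D/2<d_i\le D\},\qquad D_0=\frac{D}{n^5\delta}.
\]
Let $N\ge1$ be the least integer such that $2h(nD)\le2^Nh(D_0)$. Then $|\Cl|\le C\lambda^3N$.
\end{proposition}

We first deduce the theorem from this.

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $D$ run over the powers of $2$. Each positive number lies in at most $C\lambda$ of the intervals $[D_0,nD]$. Hence
\[
\sum_D\log\frac{h(nD)}{h(D_0)}\ \le\ C\lambda\log k.
\]
Since $N\le2+\log(h(nD)/h(D_0))$, it remains to show that at most $C\lambda\log k$ of the sets $\Cl$ are non-empty.

For a field $\KK\subseteq F'\subseteq F$ of genus $g'$, put
\[
\rho(F')=[F:F']\,\bigl(2g'-2+2[F':\KK]\bigr).
\]
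By the Hurwitz formula, $\rho$ is non-decreasing in $F'$, and $\rho(\KK)=0$. If $u\in\UU_i$ and $F'(\xi_u)$ has degree $e$ over $F'$, then the Castelnuovo--Severi inequality gives
\[
\rho(F'(\xi_u))\ \le\ \rho(F')+2(e-1)d_i .
\]
On the other hand, (A3) applied to the image of $Z$ in $\PP^1\times X_i$ shows that $\rho(F')\ge d_i/\beta$ once $F'$ contains $\xi_u$ for all $u\in\UU_i$.

Now adjoin the $\xi_u$ to $\KK$ one at a time, factor by factor, in increasing order of the $d_i$. Let $e_j$ be the degree of the $j$-th extension, and $d_{(j)}$ the value of $d_i$ for the factor involved. There are at most $rn$ steps. So for each $i$ there is a step $j$ with $e_j\ge2$ and
\[
d_{(j)}\ \le\ d_i\ \le\ 2\beta rn\,e_j\,d_{(j)}.
\]
Each such $j$ accounts for at most $C\lambda+\log e_j$ values of $D$. As $\prod e_j\le k$, the total is at most $C\lambda\log k$.
\end{proof}

The proof of Proposition~\ref{OneScale} uses the following form of Siegel's lemma.

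\begin{lemma}\label{Siegel}
Let $M$ be a line bundle on $Z$ of degree $\le\ell$, where $\ell>0$. Let $V\to H^0(Z,M)^{\oplus p}$ be a linear map from a finite-dimensional complex vector space, and suppose that the induced $\KK$-linear map $\KK\otimes V\to F^{\oplus p}$ has rank $\le H$. Then the elements of its kernel that lie in $\CC[t]\otimes V$ and have degree $\le\ell/k$ in $t$ span a $\KK$-subspace of codimension $\le2H$ in $\KK\otimes V$.
\end{lemma}

\begin{proof}
By adjunction, every line subbundle of $t_*M$ has degree $\le\ell/k$. So the image of $V\otimes\OO_{\PP^1}\to t_*M^{\oplus p}$ has degree $\le H\ell/k$. The kernel is therefore $\bigoplus\OO(-e_j)$ with $e_j\ge0$ and $\sum e_j\le H\ell/k$. At most $H$ of the $e_j$ exceed $\ell/k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{OneScale}]
Set
\[
\mu=\lceil N/\log n\rceil,\qquad q=72rN,\qquad s=14q\lceil\lambda\rceil .
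\]
We may assume that $|\Cl|\ge s$. For $Q\subseteq\UU_\Cl$, let $V_Q$ be the space of polynomials in the $x_u$, $u\in Q$, of degree $\le1$ in each variable.

\medskip\noindent\emph{Step 1: the factors of small degree.}
Put $B=\{i\mid d_i\le D_0\}$ and $V_0=V(D_0)$. Let $D_1=n^2\delta D_0=D/n^3$, and let $V_1$ consist of the elements of $V(D_1)$ involving only the variables of $\UU_B$. Products of at most $n^2\delta$ elements of $V_0$ lie in $V_1$. Fix a $\KK$-subspace
\[
U\subseteq\KK\otimes V_0,\qquad\dim_\KK U=h(D_0),
\]
on which evaluation at $\xi$ is injective.

Apply Lemma~\ref{Siegel} to evaluation on $V_1$, with $\ell=nD_1$. The resulting polynomials vanish on $Z$, and they are sections of a line bundle on $Y_B$ of degree $\le2nD_1$ on $Z$. Lemma~\ref{Threshold}, starting from the zero boundary, gives a divisor $\Delta_0$ on $Y_B$ which is lc at $\eta$, whose center $W_0$ satisfies all these equations, and for which $\Delta_0\cdot Z\le2\beta n^2D_1\le D$. Let $\overline V_0$ and $\overline V_1$ be the images of $\KK\otimes V_0$ and $\KK\otimes V_1$ in $\CC(W_0)$. Then
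\begin{equation}\label{BaseBound}
\dim_\KK\overline V_1\ \le\ 2h(D_1)\ \le\ 2^Nh(D_0),\qquad \dim_\KK\overline V_0\ \ge\ h(D_0).
\end{equation}

We claim that $m_0=\dim W_0-1$ is at most $N$. The space $\overline V_0$ contains $1$ and a transcendence basis of $\CC(W_0)$ over $\KK$. Extend the lexicographic valuation attached to this basis to a valuation of $\CC(W_0)$ with values in $\QQ^{m_0}$. Its values on $\overline V_0\setminus\{0\}$ form a finite spanning set. Choose $f_1,\dots,f_{m_0}\in\overline V_0$ whose values have determinant of maximal absolute value. By Cramer's rule, every value on $\overline V_0\setminus\{0\}$ is a combination of these with coefficients in $[-1,1]$. So the $2^{m_0}$ spaces
\[
f_1^{3\epsilon_1}\cdots f_{m_0}^{3\epsilon_{m_0}}\,\overline V_0\qquad(\epsilon_j\in\{0,1\})
\]
have disjoint sets of values, and their sum is direct. They lie in $\overline V_1$, since $3m_0+1\le3\beta n+1\le n^2\delta$. The claim now follows from \eqref{BaseBound}.

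Next, choose a maximal $Q_0\subseteq\UU_\Cl$ such that evaluation at $\xi$ is injective on $U\otimes V_{Q_0}$. Since $V_0\otimes V_Q\subseteq V(nD)$ for all $Q\subseteq\UU_\Cl$, we have $|Q_0|\le N$. By maximality, for every $u\in\UU_\Cl$ we can write
\begin{equation}\label{XiFormula}
\xi_u=\frac{\phi_u(\xi)}{\phi_u'(\xi)},\qquad \phi_u,\phi'_u\in U\otimes V_{Q_0},\quad \phi'_u(\xi)\ne0 .
\end{equation}
Let $J_0$ be the set of those $i$ for which $\UU_i$ meets $Q_0$.

\medskip\noindent\emph{Step 2: a center for each set of $s$ factors.}
For $Q\subseteq\UU_\Cl$ with $|Q|\le q$, define
\[
\RR_Q\subseteq\CC[t]\otimes V_0\otimes V_Q
\]
to be the space of polynomials of degree $\le(q+1)D/k$ in $t$ all of whose $x$-derivatives of order $<\mu$ vanish at $\xi$. These spaces increase with $Q$. The number of derivatives involved is at most $(rn+1)^{\mu-1}\le2^{2N}$, and each takes values in a $\KK$-space of dimension $\le h(nD)$. By Lemma~\ref{Siegel},
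\begin{equation}\label{Codim}
\mathrm{codim}\bigl(\KK\cdot\RR_Q\ \subseteq\ \KK\otimes V_0\otimes V_Q\bigr)\ \le\ 2^{3N}h(D_0).
\end{equation}

Let $J\subseteq\Cl$ have $s$ elements, and put $I=B\cup J_0\cup J$. The spaces $\RR_Q$ with $Q\subseteq\UU_J$ give sections of a single line bundle on $Y_I$, of degree $\le(q+2+rs)D$ on $Z$. These sections vanish to order $\ge\mu$ at $\eta$. The pullback of $\Delta_0$ to $Y_I$ has center $W_0\times X_{J_0\cup J}$, in which $\eta$ has codimension $\le N+\beta(N+s)$. So Lemma~\ref{Threshold} gives a divisor $\Delta_J$ on $Y_I$, lc at $\eta$, whose center $W_J$ lies over $W_0$ and satisfies all the equations $\RR_Q$ with $Q\subseteq\UU_J$. Using (A1), we find
\begin{equation}\label{Cost}
(K_{X_I}+\Delta_J)\cdot Z\ \le\ C\Bigl(s+\frac{s^2}{\mu}\Bigr)D\ \le\ C\lambda^3ND .
\end{equation}

We write $\phi(w_J)\in\CC(W_J)$ for the restriction to $W_J$ of a polynomial $\phi\in\KK[x_u:u\in\UU_I]$. Fix a valuation $v_J$ of $\CC(W_J)$ centered at $\eta$. Then
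\begin{equation}\label{Units}
v_J(\phi(w_J))=0\qquad\text{whenever }\phi(\xi)\ne0 .
\end{equation}
In particular, this holds for every non-zero $\phi\in U$.

\medskip\noindent\emph{Step 3: a few coordinates on $W_J$ determine most of the others.}
Fix $J$. For a set $R$ of variables, write $x^R=\prod_{u\in R}x_u$ and $\partial^R=\prod_{u\in R}\partial/\partial x_u$. Given $Q\subseteq\UU_J$ with $|Q|\le q$, call $R\subseteq Q$ a \emph{face} of $Q$ if
\[
(\partial^{R'}\phi)(w_J)=0\qquad\text{for all }\phi\in\RR_Q\text{ and all }R'\subseteq R .
\]
The empty set is a face, and subsets of faces are faces. If $R\subseteq Q\subseteq Q'$ and $R$ is a face of $Q'$, then it is a face of $Q$.

The set $Q$ has at most $2^{3N}$ faces. Indeed, consider a non-zero sum $\phi=\sum c_Rx^R$ over the faces of $Q$, with $c_R\in U$. If $R$ is maximal subject to $c_R\ne0$, then $(\partial^R\phi)(w_J)=c_R(w_J)\ne0$ by \eqref{Units}. So $\phi\notin\KK\cdot\RR_Q$, and the bound follows from \eqref{Codim}. Consequently every face has at most $3N$ elements.

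Suppose that $|Q|<q$ and that $R$ is a face of $Q$. We say that $(Q,R)$ \emph{predicts} an element $u\in\UU_J\setminus Q$ if $R$ is a face of $Q\cup\{u\}$ but $R\cup\{u\}$ is not.

\begin{claim}
Some pair $(Q,R)$ predicts at least a proportion $1-\frac1{4r}$ of the elements of $\UU_J\setminus Q$.
\end{claim}

Suppose not, and let $f(j)\in[1,2^{3N}]$ be the average number of faces of a $j$-element subset of $\UU_J$. Take a subset $Q'$ with $j+1\le q$ elements, and consider the pairs $(R,u)$ with $R$ a face of $Q'$ and $u\in Q'$. Those with $u\in R$ number $\sum_R|R|$. So do those for which $u\notin R$ and $R\cup\{u\}$ is a face. For all the remaining pairs, $(Q'\setminus\{u\},R)$ predicts $u$. Averaging over $Q'$ gives
\[
\Bigl(1-\frac{6N}{j+1}\Bigr)f(j+1)\ \le\ \Bigl(1-\frac1{4r}\Bigr)f(j).
\]
For $48rN\le j<72rN=q$, this implies $f(j+1)\le(1-\frac1{8r})f(j)$. Then $f(q)\le e^{-3N}2^{3N}<1$, which is absurd. This proves the claim.

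For each $J$, fix such a pair $(Q_J,R_J)$. At most $q+s/4\le s/2$ elements of $\UU_J$ are left unpredicted, counting those of $Q_J$. Hence
\begin{equation}\label{Half}
\text{for at least $s/2$ indices $i\in J$, every $u\in\UU_i$ is predicted.}
\end{equation}

We now express the predictions by formulas that do not depend on $J$. For each triple $(Q,R,u)$ with $R\subseteq Q\subseteq\UU_\Cl$, $|Q|<q$ and $u\in\UU_\Cl\setminus Q$, choose a general element
\[
\alpha_ux_u-\gamma_u\ \in\ \sum_{R'\subseteq R}\partial^{R'}\RR_{Q\cup\{u\}},\qquad \alpha_u,\gamma_u\in\KK\otimes V_0\otimes V_Q .
\]
The dependence on $(Q,R)$ is omitted from the notation. Suppose that $(Q,R)$ predicts $u$ for some $J$. Then every element of this space vanishes at $w_J$, while the $x_u$-derivative of some element does not. There are only finitely many $J$, so one general choice ensures that, for all such $J$,
\begin{equation}\label{Prediction}
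\alpha_u(w_J)\ne0\qquad\text{and}\qquad x_u(w_J)=\frac{\gamma_u(w_J)}{\alpha_u(w_J)} .
\end{equation}

\medskip\noindent\emph{Step 4: applying the formulas to all of $\Cl$.}
Still for a given $(Q,R)$, put
\[
\theta_u=\gamma_u\phi_u'-\alpha_u\phi_u,\qquad
\widetilde P_i=\Bigl(\prod_{u\in\UU_i}\alpha_u\Bigr)^{\delta}P_i\bigl((\gamma_u/\alpha_u)_{u\in\UU_i}\bigr),
\]
the latter for $i\in\Cl$ with $\UU_i\cap Q=\emptyset$. These are polynomials over $\KK$ in the variables of $\UU_B\cup Q\cup Q_0$. Taking $(Q,R)=(Q_J,R_J)$, let $S_J$ be the set of those $i\in\Cl$ with $\UU_i\cap Q_J=\emptyset$ such that
\[
\widetilde P_i(w_J)=0\qquad\text{and}\qquad v_J(\theta_u(w_J))>v_J(\alpha_u(w_J))\ \text{ for all }u\in\UU_i .
\]
By \eqref{XiFormula} and \eqref{Units}, these conditions say that the $\gamma_u/\alpha_u$ are well-defined rational functions on $W_J$, that they satisfy the equation $P_i$, and that they specialize along $v_J$ to the $\xi_u$. So \eqref{Half} and \eqref{Prediction} give
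\begin{equation}\label{Overlap}
|S_J\cap J|\ \ge\ s/2 .
\end{equation}

Moreover, these functions define a rational map $W_J\dashrightarrow X_{S_J\setminus I}$. Specializing along $v_J$ shows that the closure of its graph contains the image of $Z$. Proposition~\ref{FewMaps} and \eqref{Cost} therefore bound $\sum_{i\in S_J\setminus I}d_i$ by $C\lambda^3ND$. Each $d_i$ in this sum exceeds $D/2$, and $|S_J\cap I|\le N+s$. Hence
\begin{equation}\label{Size}
|S_J|\ \le\ M,\qquad\text{where } M=C\lambda^3N .
\end{equation}

\medskip\noindent\emph{Step 5: few sets $S_J$ occur.}
Fix $(Q,R)$, and consider only those $J$ with $(Q_J,R_J)=(Q,R)$. Let $\mathcal G$ be the space of polynomials with coefficients in $\overline V_1$, of degree $\le n^2\delta$ in each variable of $Q\cup Q_0$. Since $W_J$ lies over $W_0$, the elements of $\mathcal G$ can be evaluated at every such $w_J$. By \eqref{BaseBound},
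\[
\frac{\dim_\KK\mathcal G}{\dim_\KK U}\ \le\ \Pi,\qquad\text{where }\Pi=2^N(n^2\delta+1)^{q+N}.
\]
Every product appearing below is a combination of products of at most $1+rn+rn\delta\le n^2\delta$ elements of $\KK\otimes V_0\otimes V_{Q\cup Q_0}$. So it defines an element of $\mathcal G$.

First attach to $J$ the set $A$ of those members of the list $(\alpha_u)_u,(\widetilde P_i)_i$ that do not vanish at $w_J$, and let $g_A$ be their product. We assert that the spaces $U\cdot g_A\subseteq\mathcal G$, for the sets $A$ that occur, have dimension $\dim U$ and form a direct sum. Suppose that $\sum c_Ag_A=0$, with $c_A\in U$ not all zero. Take $A$ minimal with $c_A\ne0$, and evaluate at a point $w_J$ giving rise to $A$. All the other terms vanish, and by \eqref{Units} this one does not. This proves the assertion, so at most $\Pi$ sets $A$ occur.

Now fix $A$ as well, and let $\Omega$ be the set of $u$ with $\alpha_u(w_J)\ne0$. Attach to $J$ the set
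\[
A'=\{u\in\Omega\mid v_J(\theta_u(w_J))>v_J(\alpha_u(w_J))\},
\]
and put
\[
g'_{A'}=\prod_{u\in A'}\alpha_u\prod_{u\in\Omega\setminus A'}\theta_u .
\]
At a point $w_J$ giving rise to $A'$, the function $g'_{A'}$ is non-zero, and $g'_{A''}$ has strictly larger valuation unless $A''\supseteq A'$. Given a non-trivial relation $\sum c_{A'}g'_{A'}=0$ with $c_{A'}\in U$, take $A'$ maximal with $c_{A'}\ne0$. By \eqref{Units}, at the corresponding point this term has strictly smaller valuation than all the others, which is impossible. So at most $\Pi$ sets $A'$ occur.

The data $(Q,R,A,A')$ determine $S_J$. The number of distinct sets $S_J$ is therefore at most
\[
(2rn+1)^q\,\Pi^2\ \le\ 2^{7q\lambda}\ \le\ 2^{s/2}.
\]

To conclude, fix a subset of $\Cl$ with at most $M$ elements. The proportion of $s$-element sets $J\subseteq\Cl$ that meet it in at least $s/2$ elements is at most $2^s(M/|\Cl|)^{s/2}$. By \eqref{Overlap} and \eqref{Size},
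\[
1\ \le\ 2^{s/2}\cdot2^s\,(M/|\Cl|)^{s/2}.
\]
Thus $|\Cl|\le8M$, as required.
\end{proof}

\section{Proof of Theorem~\ref{ThmC}}\label{sec5}

By Lemma~\ref{VeryGeneralPoint} and Theorem~\ref{Main}, a curve of gonality $\gamma$ through a very general point of a product of at most $n$ curves, with genera between $2$ and $g$, dominates at most
\begin{equation}\label{FewFactors}
C\log^4(ng)\cdot\log\gamma
\end{equation}
of the factors. Here $C$ is absolute. We apply this to the curves in a tower of fibrations of $T$.

Regard all the fields $\CC(X_i)$ and $\CC(X_j')$ as subfields of $\CC(T)$. Let $E_i$ be the algebraic closure of $\CC(X_1\times\dots\times X_i)$ in $\CC(T)$, so that $E_0=\CC$ and $E_n=\CC(T)$. Put
\[
k_i=[E_i:E_{i-1}\cdot\CC(X_i)],\qquad
J_i=\{j\mid\CC(X_j')\subseteq E_i,\ \CC(X_j')\not\subseteq E_{i-1}\}.
\]
The sets $J_i$ partition $\{1,\dots,n\}$. The product of the $k_i$ is the degree of $T$ over $\prod X_i$, so it is at most $k$.

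Since $E_{i-1}$ is algebraically closed in $E_i$, the extension $E_i/E_{i-1}$ defines a family of irreducible curves, each of degree $k_i$ over $X_i$ and hence of gonality $\le k_ig$. The general member dominates $X_j'$ for every $j\in J_i$. Moreover the family covers $\prod_{j\in J_i}X_j'$, because $T$ does. So \eqref{FewFactors} gives
\[
\sum_{k_i\ge2}|J_i|\ \le\ C\log^4(ng)\sum_{k_i\ge2}\log(k_ig)\ \le\ C'\log^4(ng)\cdot\log g\cdot\log k .
\]

Now let $j\in J_i$ with $k_i=1$. The members of the family are then copies of $X_i$, and we get a family of non-constant maps $X_i\to X_j'$. By the theorem of de Franchis it is constant. Thus $x_j'=f_j(x_i)$ on $T$ for a single map $f_j\colon X_i\to X_j'$. Distinct $j$ of this kind belong to distinct $i$, since $T$ dominates $\prod X_j'$. It follows that the projection $T\to\prod X_j'$ factors dominantly through the product of the $f_j$ with the identity maps of the remaining factors. Therefore $\prod\deg f_j\le k$, and all but at most $\log_2k$ of the $f_j$ are isomorphisms. This proves Theorem~\ref{ThmC}. \qed

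\begin{question}
Can the logarithmic factors in Theorems~\ref{ThmA}--\ref{ThmC} be removed? Does $\irr(X^n)$ grow faster than every polynomial when $X$ is an elliptic curve or a K3 surface? Our argument does not apply to these, since (A3) uses the positivity of the canonical bundle.
\end{question}

\begin{thebibliography}{99}

\bibitem{AP} A.~Alzati and G.\,P.~Pirola, \emph{On the holomorphic length of a complex projective variety}, Arch. Math. \textbf{59} (1992), 398--402.

\bibitem{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem{Chen} N.~Chen, \emph{Multiplicative bounds for measures of irrationality on complete intersections}, arXiv:2111.05549.

\bibitem{CCZ} N.~Chen, B.~Church and J.~Zhao, \emph{Curves on complete intersections and measures of irrationality}, arXiv:2406.12101.

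\bibitem{CM} N.~Chen and O.~Martin, \emph{Rational maps from products of curves to surfaces with $p_g=q=0$}, arXiv:2111.08194.

\bibitem{Primer} N.~Chen and O.~Martin, \emph{A primer on measures of irrationality}, La Matematica \textbf{5} (2026); arXiv:2509.03783.

\bibitem{Ein} L.~Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. \textbf{94} (1988), 163--169.

\bibitem{HM} C.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007), 119--136.

\bibitem{HLW} D.~Haussler, N.~Littlestone and M.~Warmuth, \emph{Predicting $\{0,1\}$-functions on randomly drawn points}, Inform. and Comput. \textbf{115} (1994), 248--292.

\bibitem{IMZ} E.~Izadi, O.~Martin and J.~Zhang, \emph{On some birational invariants of symmetric squares of curves}, arXiv:2612.00298.

\bibitem{Kaw97} Y.~Kawamata, \emph{On Fujita's freeness conjecture for $3$-folds and $4$-folds}, Math. Ann. \textbf{308} (1997), 491--505.

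\bibitem{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998), 893--899.

\bibitem{KW} D.~Kleitman and K.~Winston, \emph{On the number of graphs without $4$-cycles}, Discrete Math. \textbf{41} (1982), 167--172.

\bibitem{Kollar} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for $3$-folds and $4$-folds, Oxford Univ. Press, 2007, 134--162.

\bibitem{MOA} R.~Lazarsfeld and O.~Martin, \emph{Measures of association between algebraic varieties}, Selecta Math. \textbf{29} (2023); arXiv:2112.00785.

\bibitem{MOA2} R.~Lazarsfeld and O.~Martin, \emph{Measures of association between algebraic varieties, II: Self-correspondences}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of C.~Voisin (2023), Article~10.

\bibitem{Lee} Y.~Lee, \emph{Degree of irrationality of a product of two elliptic curves}, arXiv:2608.22178.

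\bibitem{RBG} L.~R\'onyai, L.~Babai and M.~Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. \textbf{14} (2001), 717--735.

\bibitem{Voisin} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996), 200--213.

\end{thebibliography}

\end{document}
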